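# The Critical Behavior of Hierarchical O(n) Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every number $n\ge2$ of spin components and every dimension $d>2$, the critical orbits of Dyson's hierarchical $O(n)$ model are shown to converge to one fixed point of renormalization. It is Gaussian for $d\ge4$. For $2<d<4$ it is non-Gaussian and hyperbolic, and it determines the critical exponents.

## 1. Introduction

Near its critical temperature a magnet is expected to forget almost all of its microscopic definition. Only the dimension $d$ of space and the symmetry of the spins should matter. Wilson's explanation is that renormalization carries critical systems to a fixed point. For spins in $\mathbb R^n$, as in the XY model ($n=2$) and the Heisenberg model ($n=3$), this fixed point should be Gaussian when $d\ge4$. When $2<d<4$ it should be non-Gaussian, with one unstable direction [WF].

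In 1969 Dyson introduced the hierarchical model, in which renormalization is an exact operator on the law of one spin [D]. In 1975 Bleher and Sinai found a non-Gaussian fixed point for scalar spins and $d$ close to $4$ [BS], see also [CE]. In 1983 Gawędzki and Kupiainen controlled the fixed point for $d$ close to $4$ and for large $n$ [GK]. From 1986 on, Koch and Wittwer constructed the scalar fixed point in $d=3$ with the help of a computer [KW]. Felder treated a continuous version of the scalar operator [F].

On the Gaussian side, Kozitsky studied vector spins in $d>4$ [Ko]. In $d=4$ a Gaussian limit is known at weak coupling [BBS], for the Ising model by a computer-assisted proof [HHW], and for large $n$ [W]. Bleher and Major described the ordered phase of vector models at sufficiently low temperature [BM]. A survey is [Me].

For vector spins in $d\le4$ all these results need a small parameter. As far as we know, even the existence of the XY or Heisenberg fixed point in $d=3$ has not been proved. The result of this paper needs no small parameter and no computer.

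**Theorem.** *Let $n\ge2$ and $d>2$. The critical hierarchical models with spins on a sphere, or with a $|\varphi|^4$ potential of any strength, converge under renormalization to the same fixed point. It is Gaussian if and only if $d\ge4$. For $d<4$ it is hyperbolic with one unstable direction, and susceptibility and magnetization obey universal power laws. For $d<4$ and spins on a sphere, the spin-wave singularity of the magnetization is present at every temperature below the critical one.*

Section 2 gives the precise statements. Hyperbolicity refers to rotation invariant perturbations.

### Outline of the Argument

The use of a factorization with a priori bounds, and the treatment of the unstable parameter, were suggested by Martens' construction of the periodic points of unimodal renormalization [M]. He keeps a renormalized map as an uncomposed chain of factors and confines the search to a thin set of *pure* chains, parametrized by a Hilbert cube. Pure chains inherit sign conditions from their factors. Once the geometry is frozen, renormalization becomes an affine contraction. The unstable parameter is handled by observing that the bottom moves down and the top moves up. The fixed point is then a limit of truncations which obey a priori bounds.

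Here the chain is the Lee–Yang factorization $\prod(1+\zeta_i|h|^2)$ of the Laplace transform of a block spin. Pure measures are those generated from the sphere. The unstable parameter is the variance. Freezing the measure in the kernel of renormalization gives a linear operator $T$.

In [M] the last step is Brouwer's theorem, which gives existence only. Our argument rests on an order. The operator $T$ preserves the relation "$U$ is a convex function of $V$". Modulo the temperature direction it is therefore a positive operator, and three exact identities provide a function which it strictly decreases. So $T$ contracts, and all pure families merge. Any other critical orbit is trapped between two pure families.

The sign needed in this argument is a new inequality: for a pure measure, the trace of the susceptibility matrix is a convex function of the squared magnetization. Its proof has to deal with the coupling between longitudinal and transverse fluctuations. This is Lemma 9.1.

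Several tools are borrowed. Lee–Yang zeros were used to bound cumulants by Newman [N], and in hierarchical models in [Ko] and [HHW]. The counting of sign changes is classical total positivity [Ka]. Testing an eigenfunction against the generator of a scaling is familiar from Kwong's uniqueness theorem [Kw].

Sections 3–8 contain the main argument. Two propositions about pure measures are postponed to sections 9 and 10. Section 11 treats the ordered phase, and the appendix collects the facts about sign changes.

## 2. The Renormalization Operator

Fix integers $n\ge2$, $N\ge2$ and a real number $d>2$. Put
$$\theta=N^{-2/d},\qquad s=\sqrt{\theta/N},\qquad v_G=(1-\theta)/\theta .$$
Then $\theta<1<N\theta$, and $N\theta^2<1$ exactly when $d<4$. Throughout, $\xi$ is a standard Gaussian vector in $\mathbb R^n$.

For $1\le j\le k$ divide the sites $1,\dots,N^k$ into *$j$-blocks* of $N^j$ consecutive sites. The hierarchical model with single spin law $\nu$ is the probability measure proportional to
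$$\exp\Big(\frac\beta2\sum_{j=1}^k s^{2j}\sum_{j\text{-blocks }\Lambda}\Big|\sum_{i\in\Lambda}\sigma_i\Big|^2\Big)\prod_i\nu(d\sigma_i).\tag{2.1}$$
Its total spin is denoted by $S_k$.

Let $\mu\ne\delta_0$ be a rotation invariant probability measure on $\mathbb R^n$ with finite Laplace transform $Z(h)=e^{g(h)}$. Radial functions of $h$ are regarded as functions of $t=|h|^2\in[0,\infty)$, and a dot means $d/dt$. The Hessian of $g$ has the positive eigenvalues
$$y=2\dot g\quad(n-1\text{ times}),\qquad \chi=y+2t\dot y .$$
We also need
$$r=|\nabla g|^2=ty^2,\qquad P=h\cdot\nabla g=ty,\qquad D=\Delta g=\chi+(n-1)y,$$
$$A=\Delta Z/Z=D+r,\qquad B=D+Nr .$$
Note that $\dot r=y\chi>0$ and $\dot P=(y+\chi)/2>0$. The variance of one coordinate is $v=y(0)$.

**Definition 2.1.** The class $\mathcal S$ consists of those $\mu$ for which $y$ is non-increasing. For $\mu\in\mathcal S$ let $w=y(\infty)$. The measure is *admissible* if $w=0$.

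The uniform measure on a sphere is admissible. So is every density proportional to $e^{-V(|x|^2)}$ with $V$ convex and superlinear; see section 3.

Convergence in $\mathcal S$ means locally uniform convergence of the entire functions $Z(t)$. It implies convergence in law and of all moments. Since $|Z(t)|\le e^{v|t|/2}$, the measures with $v$ in a compact subset of $(0,\infty)$ form a compact set.

There are three operations on $\mathcal S$.

1) The *dilation* $\mu^a$ is the law of $aX$, where $X$ has law $\mu$. Its transform is $Z(a^2t)$.

2) The *block* $\mathcal C\mu$ is the law of $s(X_1+\dots+X_N)$, with independent copies of $X$. Its transform is $Z(s^2t)^N$.

3) The *tilt* $\mu[\tau]$ is $e^{\tau|x|^2/2}\mu$, normalized. It is defined when $\tau\ge0$ and $\tau w<1$. Its transform is proportional to $\mathbb EZ(h+\sqrt\tau\xi)$, so $\partial_\tau y=\dot A$.

The *renormalization operator* is
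$$\mathcal R\mu=(\mathcal C\mu)[1].$$
Under (2.1) the law of $\sqrt\beta s^kS_k$ is $\mathcal R^k(\nu^{\sqrt\beta})$.

**Theorem 2.2.** *There is a fixed point $\mu_*$ of $\mathcal R$ with the following property. For every admissible $\nu$ there is $\beta_c\in(0,\infty)$ such that*
$$\mathcal R^k(\nu^{\sqrt{\beta_c}})\to\mu_* ,$$
*while the variance of $\mathcal R^k(\nu^{\sqrt\beta})$ tends to $0$ for $\beta<\beta_c$ and to $\infty$ for $\beta>\beta_c$.*

*If $d\ge4$ then $\mu_*$ is Gaussian with variance $v_G$. If $d<4$ then $\mu_*$ is not Gaussian, and it is the unique admissible fixed point.*

Let $\mathcal B$ be the Banach space of continuous radial functions with norm $\sup|Z|e^{-v_Gt/4}$. The operator acts on the hyperplane $Z(0)=1$ by $Z\mapsto \mathbb EZ(s(h+\xi))^N/\mathbb EZ(s\xi)^N$.

**Theorem 2.3.** *Let $2<d<4$. The derivative of $\mathcal R$ at $\mu_*$ is compact. It has a simple eigenvalue $\lambda\in(1,1/\theta)$, and the rest of its spectrum lies in $[0,1)$. The convergence to $\mu_*$ in Theorem 2.2 is exponential in $\mathcal B$.*

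*Let $\gamma=\log(1/\theta)/\log\lambda>1$. For every admissible $\nu$,*
$$\lim_{k\to\infty}N^{-k}\langle|S_k|^2\rangle\asymp(\beta_c-\beta)^{-\gamma}\qquad(\beta\uparrow\beta_c).$$
*As $\beta\downarrow\beta_c$, the upper and lower limits in $k$ of $N^{-2k}\langle|S_k|^2\rangle$ are $\asymp(\beta-\beta_c)^{(d-2)\gamma/2}$.*

**Theorem 2.4.** *Let $2<d<4$, let $\nu$ be uniform on a sphere, and let $\beta>\beta_c$. Add a field term $b\,e\cdot S_k$, with $|e|=1$ and $b>0$, to the exponent in (2.1). Then $M(b)=\lim N^{-k}|\langle S_k\rangle|$ exists, $M(0+)>0$, and*
$$M(b)-M(0+)\asymp b^{(d-2)/2}\qquad(b\downarrow0).$$

We say that $U$ is *convex in* $V$ if $V$ is strictly increasing in $t$ and $U\circ V^{-1}$ is convex. A function of $t$ is *quasi-convex* if it is first non-increasing and then non-decreasing; either part may be empty. Completing the square gives
$$\mathbb E\,(e^{w|\cdot|^2/2}F)(h+\sqrt\tau\xi)=\text{const}\cdot e^{\frac{wt}{2(1-\tau w)}}\;\mathbb EF\Big(\frac h{1-\tau w}+\sqrt{\frac{\tau}{1-\tau w}}\,\xi\Big).\tag{2.2}$$

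## 3. Bottom and Top

The tilt of $\mu$ by $\tau>0$ comes with the Markov operator
$$QU(h)=\frac{\mathbb E(ZU)(h+\sqrt\tau\xi)}{\mathbb EZ(h+\sqrt\tau\xi)} .$$
By Lemma 12.2 it preserves monotonicity, quasi-convexity and relative convexity.

**Lemma 3.1.** *Let $\mu,\tilde\mu\in\mathcal S$.*

1) *$A$ is non-decreasing. Unless $\mu$ is carried by a sphere, $\dot A>0$ on $[0,\infty)$.*

2) *$\mu[\tau]\in\mathcal S$ and $w(\mu[\tau])=w/(1-\tau w)$. If $\tau>0$ and $\mu$ is not Gaussian, then $\mu[\tau]$ has $\dot y<0$ on $[0,\infty)$.*

3) *If $\tilde Z/Z$ is non-decreasing (that is, $y\le\tilde y$), or quasi-convex, then the same holds after applying $\mathcal R$ to both measures.*

4) *If $\mu$ is uniform on a sphere, then $\tilde Z/Z$ is quasi-convex. If also $v=\tilde v$, then $y\le\tilde y$.*

*Proof.* 1) Let $M_j=\int|x|^{2j}d\mu$. There are $c_j>0$ with $Z=\sum c_jM_jt^j$ and $\Delta Z=\sum c_jM_{j+1}t^j$. Hence
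$$Z^2\dot A=\sum_{i<j}(j-i)c_ic_j(M_{j+1}M_i-M_{i+1}M_j)t^{i+j-1}.$$
Every term is non-negative, and the constant term is a positive multiple of $M_2-M_1^2$.

2) The value of $w$ follows from (2.2) and $e^{wt/2}\le Z\le C_\varepsilon e^{(w+\varepsilon)t/2}$.

For $0\le\alpha<1/\tau$ the function $U=e^{\alpha t/2}/Z$ is quasi-convex. Its image $QU$ is a multiple of $e^{\alpha't/2}/Z_{\mu[\tau]}$, where $\alpha'=\alpha/(1-\tau\alpha)$ is an arbitrary non-negative number. Given $t_0$, choose $\alpha'$ so that $QU$ is stationary at $t_0$. Quasi-convexity of $QU$ gives $\dot y(t_0)\le0$ for $\mu[\tau]$ when $t_0>0$, and then also at $0$. Equality would give $QU-QU(t_0)$ a triple zero. By Lemma 12.1 this forces $U$ to be constant, so $\mu$ is Gaussian.

3) The new quotient is a multiple of $Q$ applied to $(\tilde Z/Z)^N(s^2t)$.

4) If the radius is $a$ then $\Delta Z=a^2Z$, so
$$\operatorname{div}(Z\nabla\tilde Z-\tilde Z\nabla Z)=Z\tilde Z(\tilde A-a^2).$$
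Integrate over balls and use 1). The sign of $\tilde y-y$ can only change from $-$ to $+$. If $v=\tilde v$ then $\tilde A\ge\tilde A(0)=a^2$. □ (Lemma 3.1)

The argument for 2) also applies to the densities $e^{-V(|x|^2)}$ of section 2, because the signs of $ce^{-|x|^2/2\alpha}-e^{-V}$ form a part of the pattern $+,-,+$. They have $w=0$ because all their Gaussian moments are finite. For the unit sphere $Z=\prod(1+t/j_i^2)$, where $j_i$ are the positive zeros of the Bessel function $J_{n/2-1}$. So these measures are admissible.

**Lemma 3.2 (Bottom down, top up).** *Let $v'$ be the variance of $\mathcal R\mu$. Then $v'\ge\theta v$ and*
$$v'\le\frac{\theta v}{1-\theta v}\quad\text{if }\theta v<1,\qquad\qquad v'\ge N\theta v-C\log v\quad\text{if }v\ge2 .$$

*Proof.* Tilting increases $y$, which gives $v'\ge\theta v$. The upper bound follows by comparison with the Gaussian of variance $v$.

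For the last bound we may assume, by Lemma 3.1, that $\mu$ is uniform on a sphere. Let $e_i$ be independent uniform unit vectors and $\psi(\kappa)=\log\mathbb E\exp(\kappa|e_1+\dots+e_N|^2)$. Then $v'=s^2v\,\psi'(\kappa)$ with $\kappa=s^2nv/2$. Restricting all $e_i$ to one cap of radius $v^{-1/2}$ gives $\psi(\kappa)\ge N^2\kappa-C\log v$. By convexity $\psi'(\kappa)\ge\psi(\kappa)/\kappa$. □ (Lemma 3.2)

Below $v_G$ the variance thus decreases geometrically. There is $v^*>\max(2,v_G)$ above which it increases geometrically, as long as the orbit is defined. Let
$$I=[v_-,v_+]=[v_G/2,\,2v^*].$$
A variance outside $I$ never enters $I$. A measure is *critical* if its whole forward orbit is defined and has variances in $I$. These variances then lie in $[v_G,v^*]$.

For every admissible $\nu$ some dilation $\nu^a$ is critical. Indeed, the parameters $a$ which escape through the bottom and those which escape through the top form disjoint, open, non-empty sets.

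**Lemma 3.3.** *If $\mu_i\to\mu$ in $\mathcal S$ and the variances of $\mathcal R\mu_i$ are bounded, then $\mathcal R\mu$ is defined and $(\mathcal C\mu_i)[\tau]\to(\mathcal C\mu)[\tau]$ for $0\le\tau\le1$.*

*Proof.* All these measures lie in a compact set. Let $\mu'$ be a limit point of $\mathcal R\mu_i$. Multiplication by the bounded function $e^{(\tau-1)|x|^2/2}$ is weakly continuous. Taking $\tau=0$ shows that $\mu'$ is a multiple of $e^{|x|^2/2}\mathcal C\mu$. Hence $\mathbb Ee^{\theta w|\xi|^2/2}\le\mathbb EZ(s\xi)^N<\infty$, so $\theta w<1$ and $\mu'=\mathcal R\mu$. The other values of $\tau$ follow in the same way. □ (Lemma 3.3)

In particular, limit points of a critical orbit are critical.

## 4. The Frozen Operator

Given $\mu\in\mathcal S$, let $\mathbb E_h$ be the expectation for the density proportional to $e^{-|x-h|^2/2}Z(sx)^N$, and define
$$TU(h)=N\,\mathbb E_hU(sx).$$
Modulo constants, $T$ is the derivative of renormalization acting on $g$. Apart from a factor and a dilation it is an operator $Q$, so Lemma 12.2 applies to it. In the next lemma primes refer to $\mathcal R\mu$.

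**Lemma 4.1.** $\quad Tt=\theta(t+2P'+A'+n),\qquad TP=P'+A',\qquad TB=s^{-2}A'.$

*Proof.* Differentiating $Z'$ in $h$ gives $\mathbb E_h(x-h)=\nabla g'$ and $\mathbb E_h|x-h|^2=n+A'$. The first formula follows.

Let $G(x)=Ng(sx)$. Integration by parts gives
$$TP=\mathbb E_h\,x\cdot\nabla G=\mathbb E_h\,x\cdot(x-h)-n=P'+A' .$$
Finally $s^2TB=\mathbb E_h(e^{-G}\Delta e^G)=A'$, because $\Delta$ commutes with convolution. □ (Lemma 4.1)

Along an orbit $\mu_k=\mathcal R^k\mu_0$, an index denotes the time and $T^j$ the product of the operators of $j$ consecutive steps. The *temperature direction* is
$$u_k=T^kP_0=P_k+\sum_{j=1}^kT^{k-j}A_j .$$
If $\mu_0=\nu^a$, it is the derivative of $g_k$ with respect to $\log a$, modulo constants. Since every $A_j$ is non-decreasing,
$$\dot u_k\ge\dot P_k>0,\qquad \frac{\partial\log v_k}{\partial\log a}=\frac{2\dot u_k(0)}{v_k}\ge2 .\tag{4.1}$$

## 5. Pure Measures

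For $\omega\ge0$ the *seed* $\eta_\omega$ is the law of $e+\sqrt\omega\,\xi$, where $e$ is an independent uniform unit vector.

**Definition 5.1.** Let $\mathcal P_0$ consist of the measures obtained from seeds with $\omega>0$ by finitely many dilations, blocks and tilts. A measure in the closure of $\mathcal P_0$ in $\mathcal S$ is *pure*.

By (2.2), the measures obtained in this way from $\eta_0$ are pure too. The next proposition is proved in section 9.

**Proposition 5.2.**

1) *Every pure measure has a factorization*
$$Z=e^{wt/2}\prod_i(1+\zeta_it),\qquad\zeta_i\ge0,\quad\sum\zeta_i<\infty .\tag{5.1}$$

2) *For every pure measure, $D$ is non-increasing and convex in $r$.*

3) *Suppose that $\mu$ is neither Gaussian nor carried by a sphere, and that $\mu[\tau']$ is pure for $0\le\tau'\le\tau$, where $\tau>0$. Then $\mu[\tau]$ has $D_r<0$ and $D_{rr}>0$ for all $t\ge0$.*

4) *For every seed, $A$ and $B$ are concave in $P$.*

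Each factor in (5.1) contributes a concave term to $P=wt+\sum2\zeta_it/(1+\zeta_it)$. So $\ddot P\le0$.

When $\dot A>0$ we have $dD/dA=D_r/(1+D_r)$. Statement 2) then says that $D$ is convex in $A$, or equivalently that $r$ is concave in $A$.

The quantity
$$J=-\dot y(0)/v^4=2v^{-4}\sum\zeta_i^2$$
vanishes for a pure measure only if the measure is Gaussian.

A *truncated orbit* of depth $k$ is a sequence $\mu_j=\mathcal R^j(\eta_\omega^a)$, $0\le j\le k$, with $v_k\in I$. All its variances lie in $I$.

For fixed $k$ and $\omega$, the variance $v_k$ increases from $0$ to $\infty$ on the interval of parameters $a$ for which $\mu_k$ is defined. This follows from (4.1); for $\omega>0$ use also that $v_k\ge w_k\to\infty$ at the end of the interval. So for each $v\in I$ there is exactly one truncated orbit with $v_k=v$. Denote its last term by $\mu(k,\omega,v)$, and the function $y$ of this term by
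$$Y_k(\omega,v,t).$$
By (2.2) and (4.1) it is smooth in all its variables.

The a priori bounds are proved in section 10.

**Proposition 5.3.** *Let $d<4$ and $W<\infty$. Uniformly over the truncated orbits with $\omega\le W$:*

1) *$J(\mu_j)$ is bounded away from $0$;*

2) *for every $\varepsilon>0$ there are $t_0$ and $k_0$ such that $y_j(t_0)\le\varepsilon$ whenever $j\ge k_0$.*

*If instead $d\ge4$, then $J(\mu(k,0,v))\to0$ as $k\to\infty$, uniformly in $v\in I$.*

## 6. Contraction and Expansion

At time $j$ of an orbit, write
$$[U]=\frac d{dt}\Big(\frac{\dot U}{\dot u_j}\Big).$$
This expression is linear in $U$ and vanishes on $1$ and $u_j$. The inequality $[U]\ge0$ means that $U$ is convex in $u_j$. It implies $[TU]\ge0$ at time $j+1$.

**Lemma 6.1.** *Consider an orbit of pure measures for which $A_0$ and $B_0$ are concave in $P_0$. At all times*
$$[A]\le0,\qquad[B]\le0,\qquad0\le[P]\le\dot P\,[t].$$
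*In particular $A$ and $B$ remain concave in $P$.*

*Proof.* The first three inequalities hold at time $0$. Assume them at time $j$. Then $[A_{j+1}]=s^2[TB_j]\le0$. Since $r_{j+1}$ is increasing and concave in $A_{j+1}$, also $[r_{j+1}]\le0$, and so $[B_{j+1}]\le0$. Furthermore
$$[P_{j+1}]=[TP_j]-[A_{j+1}]\ge0 .$$
The last inequality follows from $[P]=\ddot P/\dot u+\dot P[t]$. □ (Lemma 6.1)

For the rest of this section let $d<4$, and consider truncated orbits with $\omega\le W$. Lemma 6.1 applies to them. Constants may depend on $W$.

**Lemma 6.2.** *For every $\varepsilon>0$ there are $C$ and $k_0$ such that, at all times $j\ge k_0$,*
$$\dot P\le\varepsilon+C\dot A,\qquad[P]\le\varepsilon[t]-C[B].$$

*Proof.* Take $t_0$ and $k_0\ge1$ from Proposition 5.3. For $t\ge t_0$ we have $\dot P\le y\le\varepsilon$, which gives both inequalities.

The closure of the set of all terms $\mu_j$ with $j\ge1$ is compact. By Lemma 3.3 and Proposition 5.3(1), Proposition 5.2(3) applies to each of its elements. Since $B=NA-(N-1)D$, we obtain uniform bounds on $[0,t_0]$:
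$$\dot A\ge c,\qquad|\ddot A|\le C,\qquad\frac d{dt}(\dot B/\dot A)\le-c .$$
Together with $\dot P\le v_+$ this gives the first inequality. For the second, observe that
$$-[B]=-\frac{\dot A}{\dot u}\frac d{dt}\Big(\frac{\dot B}{\dot A}\Big)-\frac{\dot B}{\dot A}[A]\ge\frac{c^2}{\dot u}.$$
On the other hand $[A]=\ddot A/\dot u+\dot A[t]\le0$ gives $[t]\le C/(c\,\dot u)$. Now use $[P]\le v_+[t]$. □ (Lemma 6.2)

**Proposition 6.3 (Contraction).** *We have $0\le\partial_vY_k\le1$. There is $\delta>0$ such that, for $t$ in any bounded set,*
$$|\partial_\omega Y_k(\omega,v,t)|\le C(1-\delta)^k .$$

*Proof.* Since $[t]\ge0$, the function $\dot u$ is non-increasing. Hence $\partial_vY_k=\dot u_k(t)/\dot u_k(0)\in(0,1]$.

Apply Lemma 6.2 with $\varepsilon=(1-\theta)/6$. Choose $K\ge1$ with $Ks^2\ge6C$, let $\delta=\min(1/K,(1-\theta)/2)$, and put
$$E=t+K(P-s^2B).$$
By Lemma 4.1, at time $j+1$,
$$[TE_j]=\theta[t]+(2\theta+K)[P]+\theta[A]\le\theta[t]+(2\theta+K)[P].$$
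This is always at most $3[E_{j+1}]$. For $j\ge k_0$ we get
$$(1-\delta)[E_{j+1}]-[TE_j]\ge3\varepsilon[t]-3[P]-3C[B]\ge0 .$$
At time $0$ we have $0\le[t]\le[E_0]$. By induction,
$$0\le[T^kt]\le C'(1-\delta)^k[E_k].\tag{6.1}$$

At fixed $a$ we have $\partial_\omega g_0=a^2t/2$. Therefore $\partial_\omega Y_k=a^2\dot U$, where $U=T^kt-\kappa u_k$ and $\kappa$ is chosen so that $\dot U(0)=0$. Integrating (6.1) from $0$ to $t$ gives
$$0\le\dot U(t)\le C'(1-\delta)^k\Big(\dot E_k(t)-\frac{\dot u_k(t)}{\dot u_k(0)}\dot E_k(0)\Big).$$
The last factor is bounded by compactness, and $a^2\le nv_+$. □ (Proposition 6.3)

**Proposition 6.4 (Expansion).** *There are $c,\delta>0$ and $k_0$ such that, along truncated orbits,*
$$\dot u_{k+j}(0)\ge c(1+\delta)^j\,\dot u_k(0)\qquad(k\ge k_0).$$

*Proof.* Apply Lemma 6.2 with $\varepsilon=(1-\theta)/3$. Let $K=\max(3C+1,2/v_-)$, $\delta=1/K$ and $F=KP-t$. For large $i$ the derivative of $TF_i-(1+\delta)F_{i+1}$ is
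$$1+\delta-\theta-(2\theta+1)\dot P+(K-\theta)\dot A\ge0 .$$

Lemma 6.2 with $\varepsilon=1/K$ gives $\dot F_k\le C'\dot A_k$ for large $k$. Since $\dot A_k/\dot u_k$ is non-increasing, it follows that $\dot F_k\le C''\dot u_k/\dot u_k(0)$. The operator $T^j$ preserves such inequalities between derivatives. Thus
$$C''\,\dot u_{k+j}(0)/\dot u_k(0)\ge(1+\delta)^j\dot F_{k+j}(0),$$
and $\dot F_{k+j}(0)=Kv_{k+j}-1\ge1$. □ (Proposition 6.4)

## 7. The Fixed Point

**Lemma 7.1.** *For every admissible $\nu$ there is $W$ with the following property. If the variance $v$ of $\mathcal R^{k+1}(\nu^a)$ lies in the interior of $I$, then the function $y$ of this measure satisfies*
$$Y_k(0,v,\cdot)\le y\le Y_k(W,v,\cdot).$$

*Proof.* Let $\mu=\mathcal R(\nu^a)$. Take $v'<v$ in $I$. By Lemma 3.1, the transform of $\mathcal R^k\mu$ divided by that of $\mu(k,0,v')$ is quasi-convex. It has positive derivative at $t=0$, so it is non-decreasing. Letting $v'\uparrow v$ gives the lower bound.

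The relevant parameters $a$ lie in a compact set, because $v(\nu^a)\in I$. So there are $t_1$ and $c>0$, independent of $a$, such that $y_\mu<v_-/2$ on $[t_1,\infty)$ and $\dot y_\mu\le-c$ on $[0,t_1]$.

If $W$ is large, every dilation of $\eta_W$ with variance in $I$ has $y\ge v_-/2$ and $|\dot y|\le CW^{-2}<c$. Then $y-y_\mu$ is increasing on $[0,t_1]$ and positive afterwards. So the quotient $Z/Z_\mu$ is quasi-convex. Now argue as before, with $v'\downarrow v$. □ (Lemma 7.1)

*Proof of Theorem 2.2.* Let $\nu$ be admissible and $\nu^a$ critical.

Suppose first that $d\ge4$. By (5.1), $Y_k(0,v,t)\ge v-Jv^4t$. Lemma 7.1 and Proposition 5.3 show that every limit point of the orbit is Gaussian. The only critical Gaussian has variance $v_G$, so the orbit converges to it.

Now let $d<4$. Lemma 7.1 for $\nu=\eta_0$ shows that $Y_k(0,v,\cdot)$ increases with $k$. Hence $\mu(k,0,v)$ converges to a pure measure $\mu(v)$. The convergence is uniform in $v$, because $0\le\partial_vY_k\le1$. Lemma 7.1 and Propositions 6.3 and 5.3(2) give the following statement for every admissible $\nu$.

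> $(*)$ If $k_i\to\infty$, and the variances of $\mathcal R^{k_i}(\nu^{a_i})$ lie in the interior of $I$ and tend to $v$, then these measures converge to $\mu(v)$. Their transforms converge in $\mathcal B$.

The convergence in $\mathcal B$ holds because eventually $Z\le C_\varepsilon e^{\varepsilon t}$ for each $\varepsilon>0$.

We claim that at most one of the measures $\mu(v)$ is critical. Suppose that $\mu(v)$ and $\mu(v')$ are, with $v<v'$, and fix $j$. By Lemma 3.1(3), the variance of $\mathcal R^j\mu(k,0,v)$ is at most that of $\mathcal R^j\mu(v)$. So $\mathcal R^j\mu(k,0,v)\to\mathcal R^j\mu(v)$ by Lemma 3.3, and likewise for $v'$. For large $k$ the increasing map
$$x\mapsto v\big(\mathcal R^j\mu(k,0,x)\big)$$
therefore sends $[v,v']$ into $I$. By Proposition 6.4 its derivative is at least $c(1+\delta)^j$. This is impossible for large $j$.

Every limit point of a critical orbit is critical, and has the form $\mu(v)$ by $(*)$. So all critical orbits of admissible measures converge to one measure $\mu_*$. It is fixed by Lemma 3.3. It is admissible and non-Gaussian by Proposition 5.3. Any admissible fixed point is critical, and hence equals $\mu_*$.

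Finally let $d>2$ be arbitrary, and let $a\le a'$ both be critical for $\nu$. By (4.1), $v_k(a')\ge(a'/a)^2v_k(a)$. Both variances have the same limit, so $a=a'$. Call this value $a_c$ and put $\beta_c=a_c^2$. By monotonicity, smaller parameters escape through the bottom and larger ones through the top. □ (Theorem 2.2)

## 8. Hyperbolicity

In this section $d<4$, and functions without an index belong to $\mu_*$.

Consider the radial functions in $L^2(\pi)$, where
$$\pi=Z^{N+1}e^{-(s^{-2}-1)t/2}\,dh .$$
On this space $T$ is unitarily equivalent to the operator on $L^2(dh)$ with kernel
$$\text{const}\cdot\big(Z(h)Z(x)\big)^{(N-1)/2}e^{-(s^{-2}+1)(|h|^2+|x|^2)/4}\,e^{h\cdot x/s}.$$
This kernel is symmetric. It is square integrable, because $w=0$ and $s^{-2}+1>2/s$.

The angular average of $e^{h\cdot x/s}$ is a power series in $|h|^2|x|^2$ with positive coefficients. So $T$ is a non-negative operator. By the Cauchy–Binet formula and the positivity of generalized Vandermonde determinants, all minors of its radial kernel are positive.

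Let $\lambda_0\ge\lambda_1\ge\dots\ge0$ be the eigenvalues and $e_0,e_1,\dots$ the eigenfunctions. A non-negative compact self-adjoint operator with positive kernel has a simple top eigenvalue, with a positive eigenfunction [RS, Theorem XIII.43]. Apply this to the first three exterior powers of $T$, acting on ordered tuples. With a suitable choice of signs we find:

1) $e_0$ is constant and $\lambda_0=N>\lambda_1>\lambda_2>0$;

2) $e_1$ is strictly increasing;

3) $e_2$ is strictly convex in $e_1$.

Since $e_1\perp1$, we have $\langle e_1,U\rangle>0$ for every non-constant non-decreasing $U$. Since $e_2\perp1,e_1$, the signs of $e_2$ are $+,-,+$. If $U$ is convex in $e_1$, subtract the affine function of $e_1$ which agrees with $U$ at the two zeros of $e_2$. This shows that $\langle e_2,U\rangle\ge0$, with equality only if $U$ is affine in $e_1$.

**Lemma 8.1.** $\quad\lambda_2<1<\lambda_1<1/\theta$.

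*Proof.* Lemma 4.1 gives
$$(\lambda_i-1)\langle e_i,P\rangle=\langle e_i,A\rangle=s^2\lambda_i\langle e_i,B\rangle .\tag{8.1}$$
For $i=1$ the three scalar products are positive, so $\lambda_1>1$. The function $B-NA=-(N-1)D$ is increasing. Hence $\langle e_1,B\rangle>N\langle e_1,A\rangle$, which gives $\lambda_1<1/(Ns^2)=1/\theta$.

The measure $\mu_*$ is a limit of terms of truncated orbits, so $A$ and $B$ are concave in $P$. Thus Lemma 6.1 applies to the constant orbit. Modulo constants, $\lambda_1^{-k}T^kP$ tends in $L^2(\pi)$ to a positive multiple of $e_1$. Pass to a subsequence which converges almost everywhere. It follows that $P$ is convex in $e_1$ and $A$ is concave in $e_1$.

By Proposition 5.2(3), $B$ is increasing and strictly concave in $A$. Therefore
$$\langle e_2,B\rangle<0\le\langle e_2,P\rangle ,$$
and (8.1) gives $\lambda_2<1$. □ (Lemma 8.1)

*Proof of Theorem 2.3.* The map $Z\mapsto\mathbb EZ(s(h+\xi))^N$ is a polynomial on $\mathcal B$. By (2.2) it turns the growth $e^{v_-t/2}$ into $e^{\alpha t/2}$, with $\alpha=\theta v_-/(1-\theta v_-)<v_-$. It is also smoothing. So $\mathcal R$ is analytic near $\mu_*$ and has a compact derivative there.

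At $\mu_*$ this derivative is $ZU\mapsto Z(TU-TU(0))$. The map $ZU\mapsto U$ is bounded from $\mathcal B$ to $L^2(\pi)$, because $v_G<s^{-2}-1$. Hence the non-zero eigenvalues of the derivative are among $\lambda_1,\lambda_2,\dots$, with no greater algebraic multiplicity. The value $\lambda=\lambda_1$ does occur, because $T^kP$ grows like $\lambda_1^k$ modulo constants.

By the stable and unstable manifold theorem [HPS, section 5], there are $C^2$ coordinates $(x,z)$ near $\mu_*$, with $z\in\mathbb R$, in which the two local manifolds are $z=0$ and $x=0$. In an adapted norm the operator then satisfies
$$|x'|\le(1-\delta)|x|,\qquad z'=\lambda z\,\big(1+O(|x|+|z|)\big).\tag{8.2}$$
The critical orbit converges in $\mathcal B$ by $(*)$. So it eventually lies in $z=0$ and converges exponentially.

For large $k$ the curve $a\mapsto\mathcal R^k(\nu^a)$ crosses $z=0$ transversally at $a_c$. Otherwise its tangent vectors would tend to $0$ under iteration. Since $v\circ\mathcal R$ is smooth on $\mathcal B$ near $\mu_*$, this would contradict (4.1).

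Fix a small $z_0>0$. For $a\ne a_c$ near $a_c$, follow the orbit through the chart and let $k_1(a)$ be the first time at which $|z|\ge z_0$. Let $k(a)\ge k_1(a)$ be the first time at which the variance leaves the interior of $I$. By (8.2), $\lambda^{-k_1(a)}\asymp|a-a_c|$.

The difference $k(a)-k_1(a)$ stays bounded as $a\to a_c$. If it did not, the measures at time $k_1(a)$ would accumulate on a critical measure. By $(*)$ they would then accumulate in $\mathcal B$ on $\mu_*$, although $|z|\ge z_0$. Thus
$$\lambda^{-k(a)}\asymp|\beta-\beta_c| .\tag{8.3}$$

Let $\beta<\beta_c$. Then $v_{k(a)}\in[\theta v_-,v_-]$. After this time $v_k/\theta^k$ increases by factors at most $1/(1-\theta v_k)$, whose product is bounded. Hence
$$\lim_kN^{-k}\langle|S_k|^2\rangle=\lim_k\frac{nv_k}{\beta\theta^k}\asymp\theta^{-k(a)} .$$

Let $\beta>\beta_c$. Lemma 3.2 gives $v_k\ge c(N\theta)^{k-k(a)}$ for $k\ge k(a)$. For the opposite bound, start at time $k(a)-1$. There Lemma 7.1 and Proposition 5.3(2) give
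$$|\nabla g|\le\alpha|h|+L$$
with $\alpha=v_-$ and a constant $L\ge1$. Compare $Z$ with $e^{\alpha t/2+L|h|}$, using Lemma 12.2(1) and (2.2). After one step the same inequality holds with
$$\alpha'=\frac{\theta\alpha}{1-\theta\alpha},\qquad L'=\frac{\sqrt{N\theta}\,L}{1-\theta\alpha}.$$
So $L_k^2\le C(N\theta)^{k-k(a)}$. Evaluating $1+v_kt/2\le Z_k$ at $t=L_k^{-2}$ gives $v_k\le CL_k^2$. Therefore
$$N^{-2k}\langle|S_k|^2\rangle=\frac{nv_k}{\beta(N\theta)^k}\asymp(N\theta)^{-k(a)}\qquad(k\ge k(a)).$$
Both power laws now follow from (8.3) and $N\theta=\theta^{-(d-2)/2}$. □ (Theorem 2.3)

## 9. The Convexity of Pure Measures

This section proves Proposition 5.2. Under tilting, $D$ is driven by
$$H=|\nabla^2g|^2=\chi^2+(n-1)y^2 ,$$
which is not a function of $D$. The following lemma shows that $H$ nevertheless inherits convexity from $D$.

**Lemma 9.1.** *Suppose that $\dot y<0$ on $[0,\infty)$ and that $D$ is non-increasing and convex in $r$. Then $H$ is decreasing and strictly convex in $r$.*

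*Proof.* For $r>0$ let $\partial=r\,d/dr=(ty/\chi)\,d/dt$, and put
$$p=-\partial\log y>0,\qquad q=-\partial\log\chi,\qquad z=y/\chi .$$
The relation $\chi=y+2t\dot y$ gives
$$z=1+2p,\qquad\partial p=\tfrac12z(q-p).$$
We have $-\partial D=\chi\Omega$ with $\Omega=q+(n-1)zp$. The hypotheses on $D$ say that
$$\Omega\ge0,\qquad\partial\Omega\le(1+q)\Omega .\tag{9.1}$$

Let $\phi(z)=3+1/z+(n-1)z$. We claim that $\Omega<p\,\phi(z)$, that is, $q<p(3+1/z)$.

This holds for small $r$, because $\dot\chi(0)=3\dot y(0)$ and so $q/p\to3$. Suppose there is a first point of equality. At that point $\partial p=p(z+\frac12)$, and
$$\partial\log(p\phi)-(1+q)=\frac1{2z}+p\Big((2z+1)\frac{\phi'(z)}{\phi(z)}-1\Big).$$
The quotient $\phi'/\phi$ increases with $n$. For $n=2$ the right side equals
$$\frac{z(z-2)^2(z+1)+z+2}{2z(z^2+3z+1)}>0 .$$
By (9.1), $p\phi-\Omega$ would have positive derivative at its first zero. This contradiction proves the claim.

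Now $-\partial H=2\chi^2(q+(n-1)z^2p)>2\chi^2\Omega\ge0$. Furthermore
$$\tfrac12H_{rr}=\chi D_{rr}+\chi_r^2+(n-1)\big(y_r^2+(y-\chi)y_{rr}\big).$$
Insert $r^2y_{rr}=y(p^2+p-\partial p)$ and $y-\chi=2p\chi$. The result is
$$\tfrac12r^2H_{rr}=\chi r^2D_{rr}+\chi^2q^2+(n-1)y^2p\,(p\phi-\Omega)>0 .$$
□ (Lemma 9.1)

**Lemma 9.2.** *Suppose that $\mu$ is neither Gaussian nor carried by a sphere, and that $\mu[\tau']$ satisfies statements 1) and 2) of Proposition 5.2 for $0\le\tau'\le\tau$, where $\tau>0$. Then $\mu[\tau]$ has $D_r<0$ and $D_{rr}>0$ for all $t\ge0$.*

*Proof.* Applying $\Delta$ to $\partial_\tau g=\frac12(\Delta g+|\nabla g|^2)+\text{const}$ gives
$$\partial_\tau D=\tfrac12\Delta D+\nabla g\cdot\nabla D+H .$$
The Hessian of $g$ is bounded, since $0<\chi\le y\le v$. Let $Q_{\tau',\tau}$ be the operator of the tilt from $\mu[\tau']$ to $\mu[\tau]$. These are the transition operators of the diffusion with drift $\nabla g$, run backward in the parameter. Itô's formula gives
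$$D_\tau=Q_{0,\tau}D_0+\int_0^\tau Q_{\tau',\tau}H_{\tau'}\,d\tau' .$$
Moreover $Q_{\tau',\tau}A_{\tau'}=A_\tau$, because $ZA=\Delta Z$.

By Lemma 9.1, and since $r$ is concave in $A$, each $H_{\tau'}$ is decreasing and strictly convex in $A_{\tau'}$. The formula at time $\tau/2$ and Lemma 12.2 show that $D_{\tau/2}$ is decreasing, convex and not affine in $A_{\tau/2}$.

Restart the formula at $\tau/2$. By Lemma 12.2 its first term satisfies the two strict inequalities as a function of $A_\tau$, and the integral satisfies the weak ones. □ (Lemma 9.2)

*Proof of Proposition 5.2.*

*The factorization.* This is known [Ko]; we include the short proof. Order the $\zeta_i$ decreasingly, so that $\zeta_i\le v/2i$. Then
$$Z=e^{vt/2}\prod(1+\zeta_it)e^{-\zeta_it}$$
depends continuously on a point $(v,\zeta)$ of a Hilbert cube. So (5.1) passes to limits. It holds for the seeds, and dilations and blocks act on each factor separately.

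For tilts, approximate $Z$ from below by polynomials of the form (5.1). On polynomials $e^{\tau\Delta/2}=\lim(1+\tau\Delta/2j)^j$, so it suffices to treat $1+\varepsilon\Delta$. View such a polynomial as an even function $f$ of one complex variable $h$. Its zeros are imaginary, and so are those of $f'$. In
$$\frac{f+\varepsilon\Delta f}{f'}=\frac f{f'}+\varepsilon\frac{f''}{f'}+\varepsilon\frac{n-1}h$$
all terms therefore have positive real part when $\operatorname{Re}h>0$. So $f+\varepsilon\Delta f$ has only imaginary zeros. This proves 1).

*The seeds.* For the unit sphere let $m=|\nabla g|$, and let primes denote derivatives in $|h|$. Differentiate $\chi+(n-1)y+m^2=1$ twice:
$$\chi''+\Big(2m+\frac{n-1}{|h|}\Big)\chi'=-2\chi^2+\frac{2(n-1)y'}{|h|}<0 .$$
Hence $\chi'<0$ for $|h|>0$, and $dP/dr=(1/\chi+1/y)/2$ is increasing. So $r$ is concave in $P$. Since $A=1$, this gives 4) for $\omega=0$.

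Mark the functions of the sphere with the index $0$. For $\omega>0$,
$$D=n\omega+1-r_0,\qquad A=1+n\omega+2\omega P_0+\omega^2t=1+n\omega+2\omega P-\omega^2t .$$
The function $dA/dr_0=2\omega\,dP_0/dr_0+\omega^2/(y_0\chi_0)$ is positive and has positive derivative. Therefore
$$D_r<0,\qquad D_{rr}>0\qquad\text{for all }t\ge0 .\tag{9.2}$$
The last expression for $A$ is concave in $P$, and $r$ is increasing and concave in $A$. This proves 4).

*Invariance.* Dilations and blocks rescale $D$ and $r$ by constants, so they preserve (9.2). Let $\mu\in\mathcal P_0$ satisfy (9.2), and let $\tau$ run over a compact interval $[0,\tau_1]$ with $\tau_1w<1$.

By (2.2), $\mu[\tau]$ is the convolution of a Gaussian of variance $w_\tau>0$ with a measure whose support has a finite radius $R_\tau>0$. Both numbers are continuous in $\tau$. Write the radial derivative of $g$ as $w_\tau h+m_\tau(h)$, with $h$ now a scalar. The function $m_\tau$ increases to $R_\tau$, uniformly in $\tau$ by Dini's theorem. By (5.1) it is holomorphic with positive real part on $\operatorname{Re}h>0$.

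Let $L\to\infty$. By Vitali's theorem $m_\tau(Lz)\to R_\tau$ with all derivatives in $z$, uniformly in $\tau$. At the point $h=Lz$ we get, in the same sense,
$$L(D-nw_\tau)\to(n-1)R_\tau/z,\qquad L^{-2}r\to w_\tau^2z^2 .$$
So the inequalities (9.2) hold for all large $t$, uniformly in $\tau$.

It follows that the set of $\tau$ up to which (9.2) holds is open. It is closed by Lemma 9.2. Thus (9.2) holds on $\mathcal P_0$, and 2) follows by taking limits. Statement 3) is now Lemma 9.2. □ (Proposition 5.2)

## 10. A Priori Bounds

**Lemma 10.1.** *For a pure measure $J(\mathcal C\mu)=J(\mu)/(N\theta^2)$. Along a tilt through pure measures,*
$$\partial_\tau J=-D_{rr}(0),\qquad0\le D_{rr}(0)\le\sqrt2\,(n+4)v^2J^{3/2}.$$

*Proof.* The block replaces $y(t)$ by $\theta y(s^2t)$, which gives the first formula.

At $t=0$ we have $\dot r=v^2$ and $\ddot r=4v\dot y$. So $\partial_\tau y=\dot A$ gives
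$$\partial_\tau J=-v^{-4}(\ddot A-4\dot A\dot y/v)=-A_{rr}(0)=-D_{rr}(0).$$
From $D=ny+2t\dot y$ we get
$$v^4D_{rr}(0)=(n+4)\ddot y-4(n+2)\dot y^2/v .$$
Finally $\ddot y(0)=4\sum\zeta_i^3\le4(\sum\zeta_i^2)^{3/2}=\sqrt2\,v^6J^{3/2}$. □ (Lemma 10.1)

Consider a non-Gaussian measure with a factorization (5.1). For $w<1/\ell<v$, let $\varrho(\ell)$ be the value of $r$ at the point where $y=1/\ell$. It is an increasing function. Let
$$\Phi(\ell)=\theta(\ell+1),$$
a contraction with fixed point $\ell_G=1/v_G$. Factor by factor one checks that $0\le t\ddot y\le2|\dot y|$. Hence
$$\Gamma=\dot D/\dot y=n+2+2t\ddot y/\dot y\in[0,n+2].$$

**Lemma 10.2.** *If $N\theta\varrho_\mu(\Phi\ell)>(n+2)/\ell$, then $\varrho_{\mathcal R\mu}(\ell)$ is defined and*
$$\varrho_{\mathcal R\mu}(\ell)=N\theta\,\varrho_\mu(\Phi\ell)-\int_0^1\frac{\Gamma_\tau}{(\ell+1-\tau)^2}\,d\tau .\tag{10.1}$$
*Here $\Gamma_\tau$ belongs to $(\mathcal C\mu)[\tau]$ and is evaluated where $1/y=\ell+1-\tau$. The integral lies in $[0,(n+2)/\ell]$.*

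*Proof.* The block multiplies $y$ by $\theta$ and $r$ by $N\theta$. During the tilt, follow the point $t(\tau)$ where $1/y=\ell+1-\tau$. It obeys $\dot y\,dt/d\tau=y^2-\dot A$. Hence
$$\frac{dr}{d\tau}=y^2\frac{dt}{d\tau}+2ty^3=-y^2\,\Gamma .$$
So $r$ stays bounded, and by the hypothesis it stays positive. The point therefore exists up to $\tau=1$. □ (Lemma 10.2)

*Proof of Proposition 5.3.* Let $d<4$. Lemma 10.1 gives
$$J_{j+1}^{-1/2}\le\theta\sqrt N\,J_j^{-1/2}+(n+4)v_+^2 .$$
Here $\theta\sqrt N<1$, and $J_0$ is bounded below in terms of $W$. This proves 1).

Suppose that 2) fails. Lemma 3.3 and a diagonal argument give a backward orbit $\mu_0,\mu_{-1},\dots$ of pure measures with variances in $I$, with $J\ge c$, and with $w(\mu_0)>0$. The recursion $w'=\theta w/(1-\theta w)$ shows that $w(\mu_{-j})\to v_G$.

Let $\mu$ be a limit point of the $\mu_{-j}$. It is pure, non-Gaussian and critical, and it has $y\ge v_G$. Since $w$ stays bounded along its orbit, $w(\mu)=v_G$.

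Take $\ell=1/v_+$. Then $\Phi^k\ell\uparrow\ell_G$, so $\varrho_\mu(\Phi^k\ell)\to\infty$. The map $x\mapsto N\theta x-(n+2)v_+$ increases large numbers. For large $k$ we can therefore apply Lemma 10.2 $k$ times. It shows that for $\mathcal R^k\mu$ the function $y$ takes the value $v_+$ at some $t>0$. This contradicts the criticality of $\mu$ and proves 2).

Let $d\ge4$. By Lemma 10.1, $J$ does not increase along a truncated orbit. By Proposition 5.2(3), Lemma 3.3 and compactness, it drops by at least some $c(\varepsilon)>0$ at each step at which $J\ge\varepsilon$. Since $J$ is bounded when $v\in I$, the last statement follows. □ (Proposition 5.3)

## 11. The Ordered Phase

*Proof of Theorem 2.4.* The measures $\mu_k=\mathcal R^k(\nu^{\sqrt\beta})$ are pure, they have $w=0$, and $v_k\to\infty$. Comparison with the sphere of the same variance shows that $\varrho_k(\ell)\to\infty$ for every $\ell>0$. So (10.1) holds on any given half-line $[\ell_0,\infty)$ for large $k$. Denote its integral term by $I_k(\ell)$.

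For $x\ge0$ and large $k$ put
$$f_k(x)=(N\theta)^{-k}\varrho_k(\ell_G+\theta^{-k}x).$$
By (10.1),
$$f_{k+1}(x)=f_k(x)-(N\theta)^{-k-1}I_k(\ell_G+\theta^{-k-1}x).$$
Hence $f_k$ converges uniformly to a continuous non-decreasing function $f$. Since $\varrho_k(\ell_G)\to\infty$, we have $f(0)>0$.

We first determine the limit of $I_k$. For fixed $\ell>0$, iterating (10.1) gives
$$(N\theta)^{-k}\varrho_k(\ell)=(N\theta)^{-j}\varrho_j(\Phi^{k-j}\ell)+O((N\theta)^{-j}).$$
Let $k\to\infty$ and then $j\to\infty$. We find $\varrho_k(\ell)\sim L_k^2$, where $L_k^2=f(0)(N\theta)^k$. By the proof of Lemma 10.2, the same holds for $(\mathcal C\mu_{k-1})[\tau]$, uniformly in $\tau\in[0,1]$.

In terms of the radial derivative $m$ of $g$, this says that $m(L_kz)/L_k\to1$ for $z>0$. As in section 9, Vitali's theorem gives convergence of all derivatives. Thus $y\to1/z$ and $\chi\to0$ smoothly in $z$, and $\Gamma=n-1+d\chi/dy\to n-1$. Consequently
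$$I_k(\ell)\to\frac{n-1}{\ell(\ell+1)}\qquad\text{locally in }C^1 .$$

Differentiate (10.1):
$$\varrho_{k+1}'=N\theta^2\,\varrho_k'\circ\Phi-I_k' .$$
Since $N\theta^2<1$, the functions $\varrho_k'$ are uniformly bounded on each interval $[\ell_G,\ell_G+K]$.

For small $x>0$ choose $k$ with $\theta K<\theta^{-k}x\le K$. Then
$$f(x)-f(0)=\big(f_k(x)-f_k(0)\big)+\sum_{j\ge k}(N\theta)^{-j-1}\big(I_j(\ell_G)-I_j(\ell_G+\theta^{-j-1}x)\big).$$
The first term lies between $0$ and $C(N\theta)^{-k}$. Take $K$ large. Since $I_j(\ell)\le(n+2)/\ell$ and $n\ge2$, each difference in the sum then lies between two positive constants. So
$$f(x)-f(0)\asymp(N\theta)^{-k}\asymp x^{(d-2)/2}.\tag{11.1}$$

The field $b$ corresponds to $|h|=b/(\sqrt\beta s^k)$. If $M_k=N^{-k}|\langle S_k\rangle|$, then at this point $r=\beta M_k^2(N\theta)^k$ and $1/y=b/(\beta M_k\theta^k)$. Thus $M_k$ is characterized by the equation
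$$\beta M^2=f_k\Big(\frac b{\beta M}-\theta^k\ell_G\Big).$$
Its left side increases with $M$ and its right side decreases. Therefore $M_k$ converges to the unique positive solution $M(b)$ of $\beta M^2=f(b/\beta M)$. In particular $\beta M(0+)^2=f(0)>0$, and (11.1) gives the stated singularity. □ (Theorem 2.4)

## 12. Appendix

The two lemmas below are classical in substance [Ka]. We prove them because we need multiplicities at $t=0$.

**Lemma 12.1.** *Let $f\not\equiv0$ be continuous on $[0,\infty)$, exponentially decaying, and with at most $l$ sign changes. Then*
$$F(t)=\int_{\mathbb R^n}e^{h\cdot x}f(|x|^2)\,dx$$
*has at most $l$ zeros in $[0,\infty)$, counted with multiplicity. For large $t$ it has the last sign of $f$.*

*Proof.* We have $F=\sum c_j\varphi(j)t^j$ with $c_j>0$ and $\varphi(\alpha)=\int|x|^{2\alpha}f(|x|^2)\,dx$. By Descartes' rule for integrals [PS, Part V, Chapter 1], $\varphi$ has at most $l$ zeros in $[0,\infty)$.

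If $F$ vanishes to order $i$ at $0$, then $0,\dots,i-1$ are among these zeros. So the sequence $\varphi(j)$ changes sign at most $l-i$ times. By Descartes' rule for power series, $F$ has at most $l-i$ positive zeros, with multiplicity. For large $j$, $\varphi(j)$ has the last sign of $f$. □ (Lemma 12.1)

The function $QU$ is a positive function times such a transform of a positive multiple of $U$. So Lemma 12.1 applies to the pair $U$, $QU$. We assume that $U$ is continuous and $Z|U|\le Ce^{\alpha t/2}$ with $\tau\alpha<1$. This holds in every application above.

**Lemma 12.2.**

1) *If $U$ is non-decreasing and not constant, then $QU$ has positive derivative on $[0,\infty)$.*

2) *If $U$ is convex in $V$, then $QU$ is convex in $QV$. Unless $U$ is affine in $V$, the second derivative of $QU$ with respect to $QV$ is positive for all $t\ge0$.*

3) *If $U$ is quasi-convex, so is $QU$.*

*Proof.* 1) Let $c=QU(t_0)$. The function $U-c$ has the signs $-,+$. So $t_0$ is the only zero of $QU-c$, it is simple, and $QU>c$ to its right.

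2) Assume that $U$ is not affine in $V$. By 1) we can choose $c_0,c_1$ so that $Q(U-c_1V-c_0)$ has a multiple zero at a given $t_0$. Then $U-c_1V-c_0$ changes sign at least twice. By convexity its signs are $+,-,+$. So the zero is exactly double, and the image is positive elsewhere.

3) Otherwise, for some $c$, the function $QU-c$ takes the signs $-,+,-$ in this order. Then $U-c$ changes sign twice, and its last sign is $+$. So $QU-c$ is eventually positive and has a third zero, which is impossible. □ (Lemma 12.2)
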